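\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Periodic center leaves]{Partially hyperbolic diffeomorphisms with periodic center leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37D30, 37C86, 37B45}
\keywords{partial hyperbolicity, center foliation, discretized Anosov flow, isotopy}

\begin{abstract}
We prove that a partially hyperbolic diffeomorphism which fixes every leaf of a one-dimensional center foliation is a discretized Anosov flow, and hence is isotopic to the identity along the leaves. If the leaves are only assumed to be periodic, then their periods are bounded and the same conclusion holds for an iterate. The dimension is arbitrary, and neither transitivity nor dynamical coherence is assumed.
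\end{abstract}

\maketitle

\section{Introduction}

Much of the work of the last twenty years on partially hyperbolic diffeomorphisms with one-dimensional center compares them with a few models. One basic model is the time-one map of an Anosov flow. More generally, $f$ is a \emph{discretized Anosov flow} if
$$f(x)=\ph_{\tau(x)}(x),$$
where $\ph$ is a continuous unit speed flow along a center foliation and $\tau$ is a continuous positive function, \cite{BFFP}, \cite{Mar}. Such a map sends every center leaf to itself. The converse has been an open question, see \cite{Mar}:

\begin{center}\textbf{The Center Fixing Question:}\end{center}
\begin{quote}
Suppose that a partially hyperbolic diffeomorphism $f$ fixes each leaf of a one-dimensional center foliation. Must $f$ be a discretized Anosov flow?
\end{quote}

The issue is uniformity. Each point $x$ is joined to $f(x)$ by a center arc, but the hypothesis gives no bound on the length of that arc.

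The answer is known to be positive in several cases. Bonatti and Wilkinson treated transitive, dynamically coherent diffeomorphisms of $3$-manifolds, \cite{BW}. In that setting they allowed the leaves to be periodic, and they needed this only in the stable manifold of one compact leaf. Martinchich proved in all dimensions that the answer is positive if the arcs from $x$ to $f(x)$ have bounded length. He also proved it when $f$ is dynamically coherent and some center leaf is dense, \cite{Mar}. We know of no earlier result that removes either of these last two hypotheses. For foliated spaces in general the statement fails: Boyle, Carlsen and Eilers showed that a flow equivalence which preserves every orbit need not be isotopic to the identity, \cite{BCE}.

Here we answer the question in full, and we allow periodic leaves.

\begin{quote}
\textbf{Main Theorem:} Let $f$ be a partially hyperbolic $C^1$ diffeomorphism of a closed connected manifold, with an invariant one-dimensional center foliation all of whose leaves are periodic. Then some iterate of $f$ fixes every leaf. Every iterate $f^m$, $m\ge1$, which fixes every leaf is a discretized Anosov flow, and is isotopic to the identity along the leaves.
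\end{quote}

The plan comes from continuum theory. Block, Keesling, Raines and \v Stimac studied homeomorphisms $h$ of a tent map inverse limit that preserve each composant, \cite{BKRS} (see also \cite{BJKK} and \cite{BS}). They used the order on the composants to prove that the arc from $x$ to $h(x)$ depends continuously on $x$, first away from the folding points and then at them. Sliding along these arcs gave an isotopy. We follow the same plan, with center leaves in place of composants. Compact leaves and periodic points play the part of the folding points.

The main difference is that in \cite{BKRS} a bound on the lengths of the arcs is available beforehand, while here it is what we have to prove. We first obtain it on invariant sets that miss the compact leaves and the periodic points. We then show that every continuum in an unstable leaf contains a point attracted to such a set, and we use these points to spread the bound. Besides the order argument we borrow a limiting argument of Birkhoff, \cite{Bir}, and the strategy used in Schmidt's game, \cite{Sch}. The use of Baire's theorem in problems of this kind goes back to Montgomery, \cite{Mon}, and Epstein, \cite{Eps}.

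\section{Definitions and Preliminary Lemmas}

Let $M$ be a closed connected Riemannian manifold and let $f:M\to M$ be a $C^1$ diffeomorphism. We assume that there are a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero bundles, with $\dim E^c=1$, and a number $\lambda<1$ such that
$$\|Df v^s\|<\|Df v^c\|<\|Df v^u\|,\qquad \|Df v^s\|\le\lambda,\qquad \|Df v^u\|\ge\lambda^{-1}$$
for unit vectors $v^*\in E^*$ based at the same point. This is partial hyperbolicity in an adapted metric, \cite{Gou}. Let $\Lambda>1$ be a bound for $\|Df\|$ and $\|Df^{-1}\|$. The bundles $E^s$ and $E^u$ are tangent to invariant foliations $\W^s$ and $\W^u$, \cite{HPS}. We write $d^s$ and $d^u$ for distance within their leaves, and $\W^s_r(x)$ and $\W^u_r(x)$ for the corresponding closed balls.

A \emph{center foliation} is a continuous foliation with $C^1$ leaves tangent to $E^c$. We fix an invariant center foliation all of whose leaves are periodic. The word \emph{leaf}, used alone, means a leaf of this foliation. Until Theorem \ref{main} we also assume that the foliation is oriented and that $f$ preserves the orientation. Let $\ph$ be the unit speed flow along the leaves. All of these hypotheses pass to the iterates of $f$, and to $f^{-1}$ with $s$ and $u$ exchanged.

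A \emph{stable move} of length $r$ goes from $x$ to a point $y\in\W^s(x)$ with $d^s(x,y)=r$. Unstable moves are defined in the same way. A \emph{center move} of length $|t|$ goes from $x$ to $\ph_t(x)$. A \emph{short path} consists of one move of each kind, in any order, each of length at most $\delta$. Moves of length zero are allowed. We choose $\delta>0$ and $C\ge1$ so that:
\begin{enumerate}
\item[(P1)] the total length of a short path from $x$ to $y$ is at most $C\,d(x,y)$;
\item[(P2)] if $d(x,y)\le\delta/C$, then there is a short path from $x$ to $y$ with its moves in any prescribed order.
\end{enumerate}
These are the standard consequences of transversality. The first holds because the three bundles are nearly constant in a small chart, and the second then follows by a degree argument. By (P1), a closed short path is trivial. In particular every compact leaf has length greater than $\delta$.

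For $n\in\mathbb Z$ put $a_n(x,t)=\int_0^t\|Df^n|_{E^c(\ph_r(x))}\|\,dr$, so that
$$f^n(\ph_t(x))=\ph_{a_n(x,t)}(f^n(x)).$$
The function $a_n$ is continuous, and it is increasing and bi-Lipschitz in $t$, with constant $\Lambda^{|n|}$. For $n\ge1$ define the closed set
$$\Gamma_n=\{(x,t)\in M\times\R \mid f^n(x)=\ph_t(x)\}.$$
If $(x,t)\in\Gamma_n$, then for all $r\in\R$ and $k\ge1$ we have
\begin{gather}
(f(x),a_1(x,t))\in\Gamma_n,\qquad (\ph_r(x),\,t+a_n(x,r)-r)\in\Gamma_n,\label{slide}\\
\Big(x,\ \sum_{j=0}^{k-1}a_{jn}(x,t)\Big)\in\Gamma_{kn}.\label{power}
\end{gather}

If the leaf of $x$ is noncompact and is fixed by $f^n$, then there is exactly one $t$ with $(x,t)\in\Gamma_n$. We call it $\tau_n(x)$. We say that $n$ \emph{controls} a set $X$ if $\tau_n$ is defined and bounded on $X$. Since $\Gamma_n$ is closed, $\tau_n$ is then continuous on $X$. By \eqref{power},
$$|\tau_n|\le|\tau_{kn}|\le k\Lambda^{kn}|\tau_n|$$
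wherever $\tau_n$ is defined. So if some integer controls $X$, then so does every $n$ for which $f^n$ fixes all the leaves through $X$.

Let $F$ be the union of the compact leaves and the periodic points of $f$. Put
$$A^+=\{x\mid\omega(x)\cap F=\emptyset\},\qquad A^-=\{x\mid\alpha(x)\cap F=\emptyset\}.$$
These sets are $f$-invariant and do not change when $f$ is replaced by an iterate. The set $A^+$ is a union of stable leaves, and its points lie on noncompact leaves.

\begin{lemma}\label{count}
The set $F$ is the union of a sequence of compact $f$-invariant sets $F_0,F_1,\dots$, each of which is covered by finitely many center arcs of length at most $\delta$. In particular the union of the noncompact leaves is dense.
\end{lemma}

\begin{proof}
Let $p$ and $y$ be fixed by $f^n$, with $d(p,y)\le\delta/(C\Lambda^n)$, and join them by a short path. By (P1) its images under $f^{n}$ and $f^{-n}$ are again short paths from $p$ to $y$. By induction this is true of its images under all powers of $f^n$. So the stable and unstable moves are trivial, and $y$ lies on a short center arc through $p$. Hence finitely many such arcs cover the fixed point set of $f^n$.

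A compact leaf that is fixed by $f^n$ is normally hyperbolic. It is therefore the maximal $f^n$-invariant set in some neighborhood, \cite[Theorem 4.1]{HPS}. A sequence of such leaves of bounded length has a subsequence which converges to another such leaf, and this subsequence must be eventually constant. Thus there are only countably many compact leaves. We take for the $F_k$ the orbits of the compact leaves and the fixed point sets of the iterates.
\end{proof}

\begin{lemma}\label{game}
Every nondegenerate continuum $Q$ in an unstable leaf meets $A^+$.
\end{lemma}

\begin{proof}
In this proof, diameters of subsets of unstable leaves refer to $d^u$. Suppose that $d^u(y,y')\le\delta$, and that $y$ and $y'$ are within $\eps$ of points $z$ and $\ph_t(z)$, where $|t|\le\delta$. By (P1),
$$d^u(y,y')\le C\,d(\ph_t(y),y')\le\kappa(\eps),$$
where $\kappa(\eps)\to0$ as $\eps\to0$, by the uniform continuity of $\ph$. Let $F_k$ be covered by $m_k$ arcs as in Lemma \ref{count}. Then in any set of diameter at most $\delta$, the points within $\eps$ of $F_k$ form at most $m_k$ sets of diameter at most $\kappa(\eps)$.

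Put $r=\delta/2$ and choose $N$ with $\lambda^{-N}\ge5$. A continuum of diameter at least $5r$ contains two subcontinua which have diameters in $[r,2r]$ and are at distance at least $3r$ from each other. To see this, take the components of two far apart points in the closed $r$-balls about them. Replacing $Q$ by a subcontinuum of an iterate, we may assume that $Q=Q_0$ has diameter in $[r,2r]$. At step $n\ge1$ we choose $Q_n$ to be one of two such subcontinua of $f^N(Q_{n-1})$. Whatever the choices, there is an $x\in Q$ with $f^{Nn}(x)\in Q_n$ for all $n$.

Assign step $n$ to $k$ if $n$ is an odd multiple of $2^k$. Choose $q_k\ge1$ with $2^{q_k}>m_k$, and divide the steps assigned to $k$ into consecutive blocks of $q_k$ steps. Choose $\eps_k>0$ so that $\Lambda^{Nq_k2^{k+1}}\kappa(\eps_k)<3r$.

Suppose that a block for $k$ begins at step $n+1$. Consider the at most $m_k$ sets formed by the points of $Q_n$ within $\eps_k$ of $F_k$. Until the block ends, their images have diameter less than $3r$, so none of them meets both of the available subcontinua. At each step of the block, choose a subcontinuum that meets at most half of those images which met the preceding continuum. At the end of the block no image is met. Hence $d(f^{Nn}(x),F_k)\ge\eps_k$.

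These times $Nn$ occur with bounded gaps. Since $F_k$ is invariant, it follows that $\omega(x)\cap F_k=\emptyset$. This holds for every $k$, so $x\in A^+$.
\end{proof}

A center arc is \emph{forward bounded} if its images under $f^n$, $n\ge0$, have bounded length. A half-leaf is forward bounded if all of its compact subarcs are. \emph{Backward bounded} is defined using $f^{-1}$. The next lemma is where the order on the leaves enters.

\begin{lemma}\label{order}
Let $L$ be a half-leaf of a noncompact leaf which is fixed by $f^m$, and let $x,y\in L$.
\begin{enumerate}
\item If $L$ is forward (or backward) bounded, then so is the arc from $f^m(x)$ to $y$.
\item If $L$ is forward bounded, $x\in A^+$ and $y\in\W^s(f^m(x))$, then $y=f^m(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $f^m$ preserves the order of the leaf, one of the half-leaves $L$ and $f^m(L)$ contains the other. The larger one contains the arc, and this proves (1).

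For (2), suppose that $y\ne f^m(x)$. By (1) the forward images of the arc from $f^m(x)$ to $y$ have bounded length. The stable distance between their endpoints tends to zero, so by (P1) their lengths are eventually greater than $\delta$. A subsequence therefore converges to a compact leaf through a point of $\omega(x)$. This contradicts $x\in A^+$.
\end{proof}

We next describe how center arcs behave near an invariant set. Let $g$ be either $f$ or the identity. Let $K$ be a compact $f$-invariant set, and let $T:M\to\R$ be a continuous function such that
$$e(y)=d\big(g(y),\ph_{T(y)}(y)\big)+\big|a_1(y,T(y))-T(f(y))\big|$$
vanishes on $K$. Fix $0<\eta\le\delta/(2\Lambda)$. Then $V=\{y\mid Ce(y)<\eta\}$ is an open neighborhood of $K$. Let $V^+$ and $V^-$ be the sets of points whose forward, respectively backward, orbit lies in $V$. A \emph{link} at $y$ is a triple $(y,t,w)$ with
$$w\in\W^s_\eta(g(y)),\qquad \ph_t(y)\in\W^u_\eta(w),\qquad |t-T(y)|\le\eta.$$
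A link is a short path from $g(y)$ to $\ph_{T(y)}(y)$, so its total length is at most $Ce(y)$.

\begin{lemma}\label{link}
\begin{enumerate}
\item There is a link at every point of $V$.
\item If $y,f(y)\in V$, then $(y,t,w)$ is a link if and only if the triple $(f(y),a_1(y,t),f(w))$ is a link.
\item For $y\in V^+$ there is a unique $t=t(y)$ with $|t-T(y)|\le\eta$ and $\ph_t(y)\in\W^s_\eta(g(y))$. The arc from $y$ to $R(y)=\ph_{t(y)}(y)$ is forward bounded. The map $R$ is continuous on $V^+$ and commutes with $f$. The corresponding statements hold on $V^-$, with $\W^u$ and backward bounded arcs.
\item If $y\in V^+\cap V^-$, then $g(y)=\ph_t(y)$ for some $t$ with $|t-T(y)|<\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) follows from (P2) and (P1).

For (2), let $(y,t,w)$ be a link. Then
$$|a_1(y,t)-T(f(y))|\le\Lambda\eta+e(y)\le\delta,$$
and the images of the stable and unstable moves have length at most $\Lambda\eta\le\delta$. So the new triple is a short path from $g(f(y))$ to $\ph_{T(f(y))}(f(y))$. By (P1) its total length is at most $Ce(f(y))<\eta$, and it is a link. The converse is proved in the same way, using $|t-T(y)|\le\Lambda(\eta+e(y))\le\delta$.

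If $y\in V^+$, then by (2) all forward images of a link at $y$ are links. So its unstable move is trivial, and the images of its center arc from $y$ have length at most $\max|T|+\eta$. Two values of $t$ would give a nontrivial closed short path. The conditions on $(y,t)$ are closed, so uniqueness gives continuity. Uniqueness and (2) give $R\circ f=f\circ R$. If $y\in V^-$, then it is the stable move that is trivial. This proves (3) and (4).
\end{proof}

Suppose now that $K$ is a compact invariant set controlled by $1$. We then use Lemma \ref{link} with $g=f$ and with $T$ a continuous extension of $\tau_1|_K$. The function $e$ vanishes on $K$ by \eqref{slide}.

\begin{lemma}\label{near}
Let $K$ be a compact invariant set which misses $F$ and is controlled by $1$. If $\eta$ is small enough, then $K$ has an open neighborhood $U\subseteq V$ with the following property. If the forward orbit of $y$ lies in $U$, then $R^j(y)\in V^+$ for all $j\ge0$. If moreover $y\in A^+$ and $f^m$ fixes the leaf of $y$, then
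$$f^m(y)=R^m(y).$$
In that case $|\tau_m(y)|\le m(\max|T|+\eta)$, and if $m=1$ then $|\tau_1(y)-T(y)|<\eta$.
\end{lemma}

\begin{proof}
The function $\tau_1$ has no zero on $K$, and its sign is $f$-invariant. So we may take $\eta$ so small that $|\tau_1|>3\eta$ on $K$, and that $\tau_1(z)$ and $\tau_1(z')$ have the same sign whenever $z,z'\in K$ and $d(f(z),z')\le2\eta$. Choose $0<\rho\le\eta$ so that the closed $2\rho$-neighborhood $N$ of $K$ satisfies the following: $N\subseteq V$; $|T|>2\eta$ on $N$; and $T(y)$ and $T(y')$ have the same sign whenever $y,y'\in N$ and $d(f(y),y')\le\eta$.

Consider an infinite forward or backward $R$-orbit on a noncompact leaf, made of points whose forward $f$-orbits lie in $N$. Its steps all have the same direction and have length greater than $\eta$. So it sweeps out a half-leaf, which is forward bounded by Lemma \ref{link}(3).

We claim that there is a $0<\theta\le\rho$ such that, if the forward orbit of $y$ stays within $\theta$ of $K$, then
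\begin{equation}\label{follow}
R^n(y)\in\W^s_\rho(f^n(y))\quad\text{for all }n\ge0.
\end{equation}
If \eqref{follow} holds for some $n$, then the forward orbit of $R^n(y)$ lies in $N$. So $R^{n+1}(y)$ is defined and lies in $\W^s(f^{n+1}(y))$. The distances $d_n=d^s(R^n(y),f^n(y))$ satisfy
\begin{equation}\label{rec}
d_{n+1}\le Ce(R^n(y))+\lambda d_n\le\delta.
\end{equation}

Suppose the claim is false. Then there are points $y_k$ whose forward orbits stay within $1/k$ of $K$, and for which \eqref{follow} first fails at some $n=n_k$. Since $e$ vanishes on $K$, induction on $n$ in \eqref{rec} shows that $n_k\to\infty$. Pass to a subsequence so that $f^{n_k}(y_k)\to z\in K$ and $R^{n_k-j}(y_k)\to b_j$ for each $j\ge0$. By (P1) we have $d(b_0,z)\ge\rho/C$. For $j\ge1$ we have
$$b_j\in\W^s_\rho(f^{-j}(z)),\qquad R(b_j)=b_{j-1}.$$
Thus the points $b_j$ belong to $A^+$, and they lie on a forward bounded half-leaf. Let $m$ be the period of their leaf. For $j\ge m$, the points $b_{j-m}$ and $f^m(b_j)$ lie on the same stable leaf. By Lemma \ref{order} they are equal. Hence
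$$b_0=f^{im}(b_{im})\in\W^s_{\lambda^{im}\rho}(z)\quad\text{for every }i\ge1.$$
This gives $b_0=z$, a contradiction, and the claim is proved.

Let $U$ be the open $\theta$-neighborhood of $K$. For $y\in A^+$ as in the statement, the points $R^n(y)$ sweep out a forward bounded half-leaf, and $R^m(y)\in\W^s(f^m(y))$. Lemma \ref{order} gives $R^m(y)=f^m(y)$. The estimates follow from $|t(y)-T(y)|\le Ce(y)<\eta$ on $V^+$.
\end{proof}

\begin{lemma}\label{bounded}
Every compact $f$-invariant set which misses $F$ is controlled by some integer.
\end{lemma}

\begin{proof}
Call a compact invariant set \emph{bad} if it misses $F$ and no integer controls it. The intersection of a chain of bad sets is bad. Indeed, suppose that $n$ controls the intersection. The neighborhood $V$ of the intersection constructed for $f^n$ contains a member of the chain, and by Lemma \ref{link}(4) that member is controlled by $n$. So if there is a bad set, Zorn's lemma gives a minimal one, $X$.

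Let $X^\circ$ be the set of points of $X$ having a neighborhood in $X$ that is controlled by some integer. It is open in $X$ and $f$-invariant. The projections to $M$ of the compact sets $\Gamma_n\cap(X\times[-j,j])$ cover $X$, so $X^\circ\neq\emptyset$ by Baire's theorem. Every compact subset of $X^\circ$ is controlled. Hence $K=X\setminus X^\circ$ is not empty. By minimality, $K$ is controlled by some $n$.

Let $V$ be the neighborhood of $K$ constructed for $f^n$. If the whole $f^n$-orbit of a point lies in $V$, then $f^n$ fixes its leaf. Every other point of $X$ has an iterate in the compact set $X\setminus V\subseteq X^\circ$. So a single iterate of $f$ fixes all the leaves through $X$. We replace $f$ by this iterate. Now $\tau_1$ is defined on $X$, bounded on $K$, and continuous on $X^\circ$, but it is unbounded on $X$.

Apply Lemma \ref{near} to $K$, both for $f$ and for $f^{-1}$. Let $U'$ be an open neighborhood of $K$ whose closure lies in both of the resulting neighborhoods. Choose $x_k\in X$ with $|\tau_1(x_k)|\to\infty$. By Lemma \ref{near} for $f^{-1}$, the backward orbit of $x_k$ leaves $U'$ when $k$ is large. Let $n_k\ge0$ be least with $y_k=f^{-n_k}(x_k)\notin U'$. Since $\tau_1$ is bounded on $X\setminus U'$, we have $n_k\to\infty$.

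We may assume that $y_k\to y\in X\setminus U'$. The forward orbit of $f(y)$ lies in the closure of $U'$, so Lemma \ref{near} gives $|\tau_1-T|<\eta$ at $f(y)$. Since $f(y)\in X^\circ$, the same inequality holds at $f(y_k)$ for large $k$. It provides a link at $f(y_k)$ with trivial stable and unstable moves. The orbit from $f(y_k)$ to $x_k$ lies in $V$, so Lemma \ref{link}(2) gives $|\tau_1(x_k)-T(x_k)|\le\eta$. This contradicts the choice of $x_k$.
\end{proof}

We will use two classical theorems about a homeomorphism $S$ of a connected manifold without boundary. If every point is periodic under $S$, then $S$ has finite order, \cite{Mon}. If $S$ has finite order and is the identity on a nonempty open set, then $S$ is the identity, \cite{New}.

\begin{lemma}\label{stable}
Let $x\in A^+$. Suppose that $f^m$ fixes all the leaves through some nonempty open subset $O$ of $\W^s(x)$. Then $\tau_m$ is defined and continuous on the whole manifold $\W^s(x)$.
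\end{lemma}

\begin{proof}
We may assume that $x\in O$. By Lemma \ref{bounded}, some $n$ controls $K=\omega(x)$. Lemma \ref{near}, applied to $f^n$, shows that $\tau_{mn}$ is bounded on the forward orbit of $x$. Hence so is $\tau_m$. Since $\Gamma_m$ is closed, $m$ controls $K$. We replace $f$ by $f^m$, keep the same $K$, and so assume that $m=1$.

Take $R$ and $U$ from Lemma \ref{near}. If $D\subseteq\W^s(x)$ is compact and $j$ is large, then the forward orbits of the points of $f^j(D)$ lie in $U$. For $y\in D$ define
$$S(y)=f^{-j-1}\big(R(f^j(y))\big).$$
Since $R$ commutes with $f$, this does not depend on $j$. It defines a continuous map of $\W^s(x)$ into itself, and $S^k(y)=f^{-j-k}(R^k(f^j(y)))$ for large $j$. By Lemma \ref{near}, $S^k(y)=y$ whenever $f^k$ fixes the leaf of $y$. So every point is periodic under $S$, and $S$ is the identity on $O$. In particular $S$ is a bijection, and by invariance of domain it is a homeomorphism. The two theorems above show that $S$ is the identity.

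Thus $f=R$ on $f^j(D)$. So $1$ controls $f^j(D)$, and therefore it controls $D$.
\end{proof}

\section{Isotopy}

Let $G_m$ be the set of points having a neighborhood on which there is a continuous function with graph contained in $\Gamma_m$. Let $G=\bigcup_{m\ge1}G_m$. By \eqref{slide}, each $G_m$ is open and invariant under both $f$ and $\ph$. By \eqref{power}, $G_m\subseteq G_{km}$. The set $G$ is the same for $f$, for $f^{-1}$ and for their iterates. Our goal is to show that $G=M$.

For $m\ge1$ and $t\in\R$, define the closed set
$$Y(m,t)=\{y\mid (y,t')\in\Gamma_m\text{ for some $t'$ with }|t'-t|\le\delta/2\}.$$
By (P1) the number $t'=t'(y)$ is unique, so it is continuous on $Y(m,t)$. Hence the interior of $Y(m,t)$ lies in $G_m$. Countably many of these sets cover $M$, so $G$ is dense by Baire's theorem.

Suppose that $(p,t)\in\Gamma_m$, and put $Y=Y(m,t)$. Choose a neighborhood $B$ of $p$ so that $|t'-t|<\delta/4$ on $Y\cap B$. Then:
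\begin{enumerate}
\item[$(*)$] if $D\subseteq B$ is connected and meets $Y$, and $\tau_m$ is defined and continuous on $D$, then $D\subseteq Y$.
\end{enumerate}
Indeed, $D\cap Y$ is both open and closed in $D$.

\begin{lemma}\label{spread}
Suppose that $\Gamma_m$ contains the graph of a continuous function defined on a neighborhood of $p$ in $\W^s(p)$. Then $p\in G$. Moreover, every stable leaf and every unstable leaf meets $G$.
\end{lemma}

\begin{proof}
We first prove that $p\in G$ under the extra assumption that $\W^u(p)$ meets $G$. Replacing $m$ by a multiple and using \eqref{power}, we may assume that $\W^u(p)$ meets $G_m$. Let $t$ be the value of the given function at $p$, and take $Y$ and $B$ as above. Choose $r>0$ so small that $(\Lambda^m+1)r<\delta/4$ and that, for every $y\in\W^s_r(p)$, we have $y\in Y$, $\W^u_r(y)\subseteq B$, and $\W^u(y)\cap G_m\ne\emptyset$.

If such a $y$ belongs to $A^-$, then $\tau_m$ is continuous on $\W^u(y)$, by Lemma \ref{stable} for $f^{-1}$. So $(*)$ gives $\W^u_r(y)\subseteq Y$. By Lemma \ref{game} for $f^{-1}$, the set $A^-$ is dense in $\W^s_r(p)$. Since $Y$ is closed, $\W^u_r(y)\subseteq Y$ for all $y\in\W^s_r(p)$. By \eqref{slide} and the choice of $r$, a further center move of length at most $r$ stays in $Y$. By (P1) and (P2), the points reached from $p$ by these three moves form a neighborhood of $p$. Hence $p\in G_m$.

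Now take any stable leaf. By Baire's theorem, some $Y(m,t)$ contains an open disc $D$ of this stable leaf. The points reached from $D$ by an unstable move followed by a center move form a set with interior, so one of them lies in $G$. Since $G$ is $\ph$-invariant, $\W^u(p')$ meets $G$ for some $p'\in D$. By the first part of the proof, $p'\in G$.

So every stable leaf meets $G$. Applying this to $f^{-1}$, so does every unstable leaf. The extra assumption is therefore always satisfied.
\end{proof}

\begin{lemma}\label{limit}
Suppose that $x_k\in A^+$, that $x_k\to p$, and that some $m$ controls the set $\{x_k\}$. Then $p\in G$. In particular $A^+\subseteq G$.
\end{lemma}

\begin{proof}
By Lemma \ref{spread} we may replace $m$ by a multiple for which $\W^s(p)$ meets $G_m$. We may also assume that $\tau_m(x_k)\to t$. Then $(p,t)\in\Gamma_m$. Take $Y$ and $B$ as above, and let $r>0$ be small.

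For large $k$ we have $x_k\in Y$ and $\W^s_r(x_k)\subseteq B$, and $\W^s(x_k)$ meets $G_m$. By Lemma \ref{stable} and $(*)$, $\W^s_r(x_k)\subseteq Y$. In the limit we get $\W^s_r(p)\subseteq Y$, and Lemma \ref{spread} gives $p\in G$. For the last statement use a constant sequence.
\end{proof}

It remains to deal with the compact leaves and the periodic points.

\begin{lemma}\label{compact}
Every compact leaf $\gamma$ is contained in $G$.
\end{lemma}

\begin{proof}
Passing to an iterate, we assume that $f(\gamma)=\gamma$. Let $\ell$ be the length of $\gamma$. We apply Lemma \ref{link} with $K=\gamma$, with $g$ the identity, and with $T\equiv\ell$. Fix $p\in\gamma$, and choose $0<\rho\le\eta$ so small that $D=\W^u_\rho(p)$ lies in $V^-$. By Lemma \ref{link}(3) there is a continuous map
$$P:D\to\W^u_{\rho+\eta}(p),\qquad P(y)=\ph_{t(y)}(y),$$
such that $P(p)=p$, $t(y)\ge\ell-\eta>0$, and the arc from $y$ to $P(y)$ is backward bounded.

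We claim that there is a nondegenerate continuum $Q\subseteq\W^u(p)$, each point of which has an infinite forward or an infinite backward $P$-orbit that lies in $D$ after its initial point. Let $D_k=\W^u_{\rho/k}(p)$. If, for some $k$, all the $P$-iterates of $D_k$ stay in $D$, take $Q=D_k$. Otherwise let $n_k$ be least with $P^{n_k}(D_k)\not\subseteq D$. Then $n_k\to\infty$, because $P(p)=p$. Let $Q$ be a Hausdorff limit of a subsequence of the continua $P^{n_k}(D_k)$. It contains $p$ and a point at unstable distance at least $\rho$ from $p$. By a diagonal argument, each of its points has an infinite sequence of successive $P$-preimages in $D$. This proves the claim.

By Lemma \ref{game} there is a point $x\in Q\cap A^+$. Its leaf is noncompact, and its $P$-orbit sweeps out a backward bounded half-leaf. Let $m$ be the period of this leaf. By Lemma \ref{order}(1) the arc from $x$ to $f^m(x)$ is backward bounded. This means that $m$ controls the set $\{f^{-j}(x)\mid j\ge0\}$. These points lie in $A^+$ and accumulate on $\gamma$. By Lemma \ref{limit}, $\gamma$ meets $G$, and so $\gamma\subseteq G$.
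\end{proof}

\begin{lemma}\label{all}
There are an $n\ge1$ and a continuous, nowhere zero function $\sigma:M\to\R$ such that $f^n(x)=\ph_{\sigma(x)}(x)$ for all $x$.
\end{lemma}

\begin{proof}
Suppose that $G\ne M$. Then $M\setminus G$ contains a minimal set $Z$ of the flow $\ph$. By Lemma \ref{compact}, $Z$ contains no compact leaf. By Baire's theorem, some $m$ controls a nonempty relatively open subset of $Z$. Finitely many $\ph$-translates of this subset cover $Z$, so by \eqref{slide} $m$ controls $Z$. In particular $f^m(Z)=Z$.

We show that $Z$ contains no periodic point of $f$. If it does, then after passing to an iterate we may assume that $1$ controls $Z$ and that $f(p)=p$ for some $p\in Z$. Apply Lemma \ref{link} with $K=Z$, and note that $T(p)=\tau_1(p)=0$. Let $y\in Z$ be very close to $p$. Join $p$ to $y$ by a stable move from $p$ to $w$, an unstable move from $w$ to $y'$, and a center move from $y'$ to $y$. Then $y'\in Z$. The forward orbit of $w$ stays close to $p$, and its backward orbit stays close to that of $y'$. So $w\in V^+\cap V^-$.

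By Lemma \ref{link}(4), $w$ is joined to $f(w)$ by a center move of length at most $|T(w)|+\eta\le\delta$. It is also joined to $f(w)$ by a short stable move. By (P1), $f(w)=w$, and hence $w=p$. Now $y'$ is joined to $f(y')$ by a short unstable move, and by a center move of small length $|\tau_1(y')|$. So $y'=p$ as well.

Thus every point of $Z$ near $p$ lies on a short center arc through $p$. Since $p$ is recurrent under $\ph$, its leaf is compact, which is a contradiction.

It follows that $Z\cap F=\emptyset$. Then $Z\subseteq A^+\subseteq G$ by Lemma \ref{limit}, contrary to the choice of $Z$. Hence $G=M$, and by compactness $M=G_n$ for some $n$. The locally defined continuous functions agree with $\tau_n$ on the noncompact leaves, whose union is dense. So they fit together to give a continuous function $\sigma$.

Finally, suppose that $\sigma(p)=0$. Each $y\in\W^s(p)$ near $p$ is then joined to $f^n(y)$ both by a short stable move and by a short center move. By (P1), $f^n(y)=y$. This is impossible for $y\ne p$.
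\end{proof}

We now drop the assumptions on orientation.

\begin{theorem}\label{main}
Suppose that every leaf of the invariant one-dimensional center foliation is periodic under $f$. Then the foliation is orientable, and some iterate of $f$ fixes every leaf. If $f^m$ fixes every leaf, then for one of the two orientations there is a continuous $\tau:M\to(0,\infty)$ with $f^m(x)=\ph_{\tau(x)}(x)$. The map
$$H:M\times[0,1]\to M,\qquad H(x,r)=\ph_{r\tau(x)}(x),$$
is an isotopy from the identity to $f^m$.
\end{theorem}

\begin{proof}
Let $\tilde M$ be the double cover of $M$ formed by the unit vectors in $E^c$, and let $\tilde f(v)=Df(v)/\|Df(v)\|$. The lifted foliation has a tautological orientation, which $\tilde f$ preserves, and all of its leaves are periodic. Apply Lemma \ref{all} to $\tilde f^2$ on each component of $\tilde M$. We obtain an $n$ and a continuous, nowhere zero function $\tilde\sigma$ with $\tilde f^n(v)=\tilde\ph_{\tilde\sigma(v)}(v)$.

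The involution $v\mapsto-v$ commutes with $\tilde f$ and reverses the flow. So $\tilde\sigma(-v)=-\tilde\sigma(v)$ on the noncompact leaves, and hence everywhere. In the same way, \eqref{slide} shows that the sign of $\tilde\sigma$ is $\tilde f$-invariant. Therefore $\{v\mid\tilde\sigma(v)>0\}$ is an $f$-invariant orientation of $E^c$. For this orientation, $f^n(x)=\ph_{\sigma(x)}(x)$ with $\sigma$ continuous and positive. In particular $f^n$ fixes every leaf.

Suppose that $f^m$ fixes every leaf. By \eqref{power} we may assume that $n=km$. For each $x$ the equation
$$\sum_{j=0}^{k-1}a_{jm}(x,t)=\sigma(x)$$
has a unique solution $t=\tau(x)$, which is positive and depends continuously on $x$. On the noncompact leaves $\tau=\tau_m$, by \eqref{power}. By density, $f^m(x)=\ph_{\tau(x)}(x)$ for all $x$.

The map $H$ is continuous and preserves each leaf. Parametrize the leaf of $x$ by $t\mapsto\ph_t(x)$. Both $t+\tau(\ph_t(x))$ and $\tau(x)+a_m(x,t)$ are continuous lifts of $f^m$ to this parameter, and they agree at $t=0$, so they are equal. Hence $H(\cdot,r)$ is given on the leaf by
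$$t\mapsto(1-r)t+r\big(\tau(x)+a_m(x,t)\big).$$
This is an increasing bijection of $\R$. If the leaf is compact of length $\ell$, it commutes with translation by $\ell$. So $H(\cdot,r)$ is a bijection of every leaf, and therefore a homeomorphism of $M$.
\end{proof}

This proves the Main Theorem. Martinchich showed that discretized Anosov flows are dynamically coherent and plaque expansive, and that they form an open and closed subset of the partially hyperbolic diffeomorphisms with one-dimensional center, in the $C^1$ topology, \cite{Mar}. Combining these results with the case $m=1$ of Theorem \ref{main}, we obtain the following.

\begin{corollary}
A partially hyperbolic diffeomorphism which fixes every leaf of a one-dimensional center foliation is dynamically coherent and plaque expansive. Having such a foliation is a $C^1$ open and closed property among partially hyperbolic diffeomorphisms with one-dimensional center.
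\end{corollary}

\end{document}
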